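\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\H{{\mathcal H}}
\def\eps{\varepsilon}
\def\na{\nabla}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

\title{Partial regularity of local minimizers of the interaction energy with less singular than Newtonian repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the repulsion at the origin is weaker than Newtonian, local minimizers of the interaction energy may concentrate on rings, shells and other lower dimensional sets, and the associated obstacle problem has no maximum principle. We prove a partial regularity theorem in the range $0<\beta<N$ of repulsive forces of size $|x|^{1-\beta}$, in every codimension. Let $k(x)$ be the dimension of the kernel of the Hessian of the potential function at $x$. At almost every point, either the minimizer is a smooth positive density on a smooth manifold of dimension $k(x)$, or its lower local dimension is at most $k(x)-\eps_0$, where $\eps_0>0$ depends only on $N$ and $\beta$. In particular, the absolutely continuous part of a local minimizer is a smooth density on an open set. The smooth pieces persist under perturbations of the interaction, and particle minimizers sample them with the optimal spacing.
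\end{abstract}

\section{Introduction}

The interaction energy of a probability measure $\mu$ on $\R^N$, $N\ge2$, and its potential function are
$$
E[\mu]=\frac12\iint W(x-y)\,d\mu(x)\,d\mu(y),\qquad \psi=W*\mu .
$$
We consider repulsion of power type. Let $V(x)=|x|^{2-\beta}/(\beta-2)$, or $V(x)=-\log|x|$ if $\beta=2$, so that
$$
\na V(x)=-\frac{x}{|x|^{\beta}},\qquad D^2V(x)=\frac1{|x|^{\beta}}\Big(\beta\,\frac{x\otimes x}{|x|^2}-\mathrm{Id}\Big).
$$
Throughout the paper $0<\beta<N$, and we assume:
\begin{enumerate}
\item[(H1)] $W$ is even, bounded below and smooth in $\R^N\setminus\{0\}$, and $W(0)=\lim_{x\to0}W(x)\in(-\infty,+\infty]$.
\item[(H2)] There is $\kappa\in(0,1]$ such that $|D^j(W-V)(x)|\le C_j|x|^{2-\beta+\kappa-j}$ for all $j\ge1$ and $0<|x|\le1$.
\end{enumerate}
Up to a constant factor, this covers the power laws $|x|^a/a-|x|^b/b$ with $2-N<b<2$ and $a>\max\{b,0\}$, and the Morse potentials that are repulsive at the origin. No radial symmetry or convexity is required.

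The goal of this work is to describe the local minimizers of $E$ in this range. The value $\beta=N$ corresponds to Newtonian repulsion. For $N\le\beta<N+2$, Carrillo, Delgadino and Mellet \cite{CDM} showed that $\psi$ solves an obstacle problem of order $N+2-\beta\le2$, and deduced that local minimizers are bounded densities. They left aside the range $\beta<N$, where the order exceeds two.

This range contains the patterns that motivated much of the subject. Balagu\'e, Carrillo, Laurent and Raoul \cite{BCLR} proved that the support of a local minimizer has dimension at least $\beta$. Their particle simulations show rings, shells and solid bodies, always of integer dimension. Some of these shapes are known explicitly for special power laws \cite{DLM,FM}, while other classes of potentials have fractal minimizers \cite{CS}. On the side of obstacle problems of higher order, the basic results are Frehse's $W^{3,2}$ and $W^{2,\infty}$ estimates for the bilaplacian \cite{F1,F2}, the work of Caffarelli and Friedman \cite{CF}, and the fractional theory in \cite{DHP}. They estimate the potential, and do not give the smoothness of the measure or of the set that carries it. For $L^2$ estimates with certain anisotropic kernels see \cite{BX}. To our knowledge, no general theorem was available which says that a ring or a shell is smooth.

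Our main result is such a theorem. The Hessian $D^2\psi$ exists at every point, and it divides the support into the sets $S_k$ on which its kernel has dimension $k$. We prove that, on $S_k$, a local minimizer is the sum of a smooth positive density on a smooth $k$-dimensional manifold and of a measure carried by a set of dimension at most $k-\eps_0$. The key step is an $\eps$-regularity estimate in the spirit of Allard's theorem for varifolds \cite{A}. It uses no maximum principle and applies to systems of particles as well.

We do not prove that the dimension of a minimizer is always an integer. The second summand can be nonzero (Remark \ref{rem:sphere}), and we do not know whether it can be fractal under (H1) and (H2).

The paper is organized as follows. Section 2 derives the Euler-Lagrange conditions, and Section 3 states the results. Section 4 treats a flat model problem, and Section 5 proves the $\eps$-regularity estimate. Smoothness is obtained in Section 6 and the dimension gap in Section 7. An appendix collects the properties of a negative Sobolev norm.

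\section{Local minimizers \& Euler-Lagrange conditions}

Let $d_\infty$ be the $\infty$-Wasserstein distance. As in \cite{BCLR,CDM}, $\mu$ is an \emph{$\eps$-minimizer} if $E[\mu]<\infty$ and $E[\mu]\le E[\nu]$ whenever $d_\infty(\mu,\nu)<\eps$. All minimizers in this paper are assumed to have compact support. By \cite[Proposition 1]{BCLR}, every $x\in\supp\mu$ satisfies
\begin{equation}\label{eq:EL}
\psi(x)\le\psi(y)\quad\mbox{for a.e. } y\in B_\eps(x).
\end{equation}
We will use only the following consequences.

\begin{definition}
A compactly supported probability measure $\mu$ is \emph{stable} if $\int_{y\ne x}|x-y|^{-\beta}d\mu(y)$ is bounded on $\supp\mu$ and, for all $x\in\supp\mu$,
\begin{equation}\label{eq:stable}
\int_{y\ne x}\na W(x-y)\,d\mu(y)=0,\qquad \int_{y\ne x}D^2W(x-y)\,d\mu(y)\ge0 .
\end{equation}
\end{definition}

If distinct points $x_1,\dots,x_n$ locally minimize $\sum_{i\neq j}W(x_i-x_j)$, then $\frac1n\sum\delta_{x_i}$ is stable. For the continuous problem we need the bounds $|D^jW(z)|\le C|z|^{2-\beta-j}$ for $j\ge1$, $-\Delta W(z)\ge c|z|^{-\beta}-C$, and
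\begin{equation}\label{eq:lip}
|\na W(z)-\na W(z')|\le C|z-z'|\,(|z|^{-\beta}+|z'|^{-\beta}),
\end{equation}
which hold on bounded sets by (H2). The first step of the next proof is the mechanism behind the dimension bound of \cite{BCLR}.

\begin{proposition}\label{prop:stable}
An $\eps$-minimizer has no atoms and is stable. Its potential is $C^1$, and $\na\psi$ is differentiable at every point, with $D^2\psi(x)=\int D^2W(x-y)\,d\mu(y)$.
\end{proposition}

\begin{proof}
Let $\Gamma_r\ge0$ be the function supported in $\overline{B_r}$ with $\Delta\Gamma_r=|B_r|^{-1}1_{B_r}-\delta_0$. Its integral is $cr^2$. If $x\in\supp\mu$, then $\psi(x)<\infty$, and averaging \eqref{eq:EL} over $B_r(x)$ gives
$$
\int\big(\Gamma_r*(-\Delta W)\big)(x-y)\,d\mu(y)\le0 .
$$
Divide by $r^2$ and let $r\to0$. Fatou's lemma gives $I(x):=\int|x-y|^{-\beta}d\mu(y)\le C$, and in particular $x$ is not an atom. Comparing with the nearest point of the support, we get $I\le2^\beta C$ in $\R^N$. Hence $\mu(B_r(x))=o(r^\beta)$ for every $x$, and $\na\psi$ is locally Lipschitz by \eqref{eq:lip}.

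To differentiate $\na\psi$ at $x$ with increment $h$, use dominated convergence on $\{|y-x|\ge2|h|\}$. The remaining region contributes $o(|h|)$, because for every $t>0$
$$
\int_{B_{2|h|}(x)}|x+h-y|^{1-\beta}d\mu(y)\le t|h|\sup I+C_t|h|^{1-\beta}\mu(B_{2|h|}(x)).
$$
Since $\psi$ is continuous, \eqref{eq:EL} holds for all $y\in B_\eps(x)$, and \eqref{eq:stable} follows.
\end{proof}

For an $\eps$-minimizer, we can thus define
$$
T(x)=\ker D^2\psi(x),\qquad S_k=\{x\in\supp\mu:\ \dim T(x)=k\}.
$$
The distance $|T-T'|$ between two planes is the distance between the orthogonal projections onto them.

\begin{lemma}\label{lem:graphs}
For every $t>0$, $S_k$ is a countable union of Borel sets $G$ such that $G$ is a graph with Lipschitz constant $t$ over a subset of a $k$-plane $T_G$, and $|T(x)-T_G|\le t$ on $G$. If $k\le\beta$, then $\mu(S_k)=0$.
\end{lemma}

\begin{proof}
Since $\na\psi=0$ on $\supp\mu$, we have $\mathrm{dist}(y-x,T(x))=o(|y-x|)$ as $y\to x$ in $\supp\mu$. Group the points of $S_k$ according to a nearby plane in a countable dense family, and according to the radius below which this ratio is small. Cutting each group into pieces of small diameter gives the sets $G$. If $k\le\beta$, then $\mu(B_r(x))=o(r^k)$ at every point, so $\mu$ vanishes on sets of finite $\H^k$ measure \cite[Chapter 6]{M}.
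\end{proof}

\section{Main results \& strategy}

\subsection{Regularity of $\mu$ and of its support}

\begin{definition}
A point of $S_k$ is \emph{regular} if, in a neighborhood of it, $\mu=\rho\,\H^k|_\Sigma$, where $\Sigma$ is a $C^\infty$ manifold of dimension $k$ and $\rho$ is a positive $C^\infty$ function. The set of these points is denoted by $\mathcal R_k$.
\end{definition}

Near a regular point $D^2\psi$ is continuous and vanishes in the directions tangent to $\Sigma$. So $\mathcal R_k$ is a smooth manifold which is relatively open in $\supp\mu$.

\begin{theorem}[Partial regularity]\label{thm:main}
There is $\eps_0\in(0,1]$, depending only on $N$ and $\beta$, with the following property. If $W$ satisfies {\rm(H1)} and {\rm(H2)} and $\mu$ is an $\eps$-minimizer, then
$$
\mu=\sum_{\beta<k\le N}\big(\rho_k\,\H^k|_{\mathcal R_k}+\nu_k\big),
$$
where $\rho_k$ is smooth and positive on $\mathcal R_k$, and $\nu_k$ is carried by a subset of $S_k$ of Hausdorff dimension at most $k-\eps_0$. More precisely, $\mu$-a.e. $x\in S_k$ is either regular or satisfies
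\begin{equation}\label{eq:drop}
\liminf_{r\to0}\frac{\log\mu(B_r(x))}{\log r}\le k-\eps_0 .
\end{equation}
\end{theorem}

Separating the top dimensional term gives a counterpart of the main theorem of \cite{CDM}.

\begin{corollary}
The absolutely continuous part of an $\eps$-minimizer is a positive $C^\infty$ density on a (possibly empty) open set. The singular part does not charge this open set, and it is carried by a set of dimension at most $N-\eps_0$.
\end{corollary}

There is also a criterion that applies at a single point. Given $k$ and $\rho_0>0$, let
\begin{equation}\label{eq:blowup}
\mu_{x,r}(A)=\frac{\mu(x+rA)}{\rho_0\,r^{k}} .
\end{equation}

\begin{theorem}[Flat points are regular]\label{thm:flat}
Let $\mu$ be an $\eps$-minimizer, $k>\beta$ and $x_0\in S_k$. If, for some $\rho_0>0$, the measures $\mu_{x_0,r}$ converge weakly to $\H^k|_{T(x_0)}$ as $r\to0$, then $x_0$ is regular.
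\end{theorem}

\begin{remark}\label{rem:sphere}
Let $W=|x|^2/2+V$ with $0<\beta\le N-2$. The global minimizer is the uniform measure on a sphere \cite{FM}, and a direct computation gives
$$
\Delta\psi=\frac{\beta(N-2-\beta)}{2(N-1-\beta)}\quad\mbox{on this sphere}.
$$
For $\beta<N-2$ the sphere is $\mathcal R_{N-1}$. For $\beta=N-2$ the Hessian vanishes on it, so that $\mu=\nu_N$. Hence the terms $\nu_k$ cannot be removed, and $\eps_0$ cannot exceed $1$ in general.
\end{remark}

\subsection{Perturbations and particles}

\begin{theorem}[Persistence of regular pieces]\label{thm:pert}
Let $\mu$ be an $\eps$-minimizer and $x_0\in\mathcal R_k$, $k>\beta$. Let $W_j$ satisfy {\rm(H1)} and {\rm(H2)} with the same $\beta$, $\kappa$ and constants, and assume $W_j\to W$ in $C^\infty_{loc}(\R^N\setminus\{0\})$. Let $\mu_j$ be stable for $W_j$, supported in a fixed ball, and weakly convergent to $\mu$. Then there are $r_0,\gamma,C>0$ such that, for $j$ large:
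\begin{enumerate}
\item[(i)] If $\mu_j$ is an $\eps_j$-minimizer for $W_j$, then all points of $\supp\mu_j\cap B_{r_0}(x_0)$ are regular points of $\mu_j$, of dimension $k$.
\item[(ii)] If $\mu_j$ is the empirical measure of $n$ distinct particles, then those in $B_{r_0}(x_0)$ lie on a Lipschitz graph over $T(x_0)$, and their mutual distances are at least $C^{-1}n^{-1/k}$. Their projections are $Cn^{-1/k}$-dense in the disc of radius $r_0/2$ around the projection of $x_0$. For $Cn^{-1/k}\le r\le r_0$, a ball of radius $r$ centered at one of them contains between $C^{-1}nr^k$ and $Cnr^k$ particles, all within distance $Cr^{1+\gamma}$ of a $k$-plane.
\end{enumerate}
\end{theorem}

No rate is needed in the convergence $\mu_j\to\mu$. Part (ii) justifies, near regular points, the practice of reading the dimension of a minimizer from a cloud of particles. For earlier work on the spacing of particles confined to a sphere or a torus, see \cite{MM,S} and the references there.

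\subsection{Strategy}

Suppose that, at some scale, $\mu$ is within $e$ of a constant density on a $k$-plane. The force vanishes on the support, so its pairing with Lebesgue measure equals its pairing with the deviation from Lebesgue measure, up to sign. In a weak norm, the force is therefore of size $e^2$. The second condition in \eqref{eq:stable} rules out fine oscillations, through a localized version of Frehse's estimate \cite{F1}. Together, these facts show that $\mu$ is much closer to a constant density at a smaller scale.

In the normal directions the Hessian of $\psi$ is positive and dominates the short range interaction. This forces the support onto an almost flat graph, and the normal variables can be eliminated at each scale. Finally, a measure of dimension close to $k$ is almost uniform at most scales, by the local entropy averages of \cite{HS}. This gives a scale at which the iteration can start.

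From now on we fix an integer $k$ with $\beta<k\le N$, and set
$$
\alpha=k-\beta,\qquad M=4N+4 .
$$
We also fix a smooth radial function $0\le\zeta\le1$ which is supported in $B_1$ and equal to $1$ on $B_{1/2}$, and put $V_0=\zeta\,(V-V(e_1))$.

\section{The flat problem}

In this section we work in $\R^k$. Let $K=\na V_0$. This kernel is odd and supported in $B_1$, and
\begin{equation}\label{eq:divK}
-\dive K=\alpha|z|^{-\beta}+S(z),\qquad S\in C^\infty(\R^k).
\end{equation}
Fix $\chi\in C_c^\infty(B_4)$ with $0\le\chi\le1$ and $\chi=1$ on $B_3$. For $0<\delta\le1$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, define
\begin{equation}\label{eq:norm}
\|f\|_\delta^2=\int|\hat f(\xi)|^2\,\langle\xi\rangle^{-\alpha-1/2}\langle\delta\xi\rangle^{-2k}\,d\xi .
\end{equation}
The parameter $\delta$ represents the distance between particles. Let $\mathcal M_\delta$ be the class of measures $m\ge0$ on $\overline{B_6}$ with mass at most $C_1$, with atoms of mass at most $\delta^k$, and such that $\int_{y\ne x}|x-y|^{-\beta}dm(y)\le C_1$ on $\supp m$. Constants in this section depend on $N$, $\beta$ and $C_1$, but not on $\delta$. The following lemma is proved in the appendix.

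\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item[(i)] We have $c\|f\|_{H^{1-M}}\le\|f\|_\delta\le C\|f\|_{L^2}$, and $\|\phi f\|_\delta\le C_\phi\|f\|_\delta$ for $\phi\in C_c^\infty$.
\item[(ii)] If $G(x,y)$ is supported in $\{|x-y|\le1\}$ and
$$|\partial_x^a\partial_y^bG|\le(\delta+|x-y|)^{1-\beta-|a|-|b|}\quad\mbox{for } |a|,|b|\le M,$$
then $|\iint G\,d\nu\,d\nu|\le C\|\nu\|_\delta^2$ for every compactly supported signed measure $\nu$.
\item[(iii)] Let $m\in\mathcal M_\delta$, $0\le\rho\le2$, $\phi\in C_c^\infty(B_6)$ and $A\ge1$. The frequencies $|\xi|\ge A$ contribute at most $C_\phi(A^{-1/2}+\delta^{1/2})$ to $\|\phi(m-\rho)\|_\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proposition}[Improvement of flatness]\label{prop:decay}
There is $e_0>0$ such that the following holds. Let $m\in\mathcal M_\delta$, $\rho\in[\frac12,2]$ and $H\in C^M(\overline{B_2};\R^k)$. Assume that, for $x\in\supp m\cap B_2$,
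\begin{align}
\Big|H(x)+\int_{y\ne x}K(x-y)\,dm(y)\Big|&\le\tau,\label{eq:F}\\
\dive H(x)+\int_{y\ne x}\dive K(x-y)\,dm(y)&\ge-\tau,\label{eq:S}
\end{align}
and that, for some $e\le e_0$,
$$
\|\chi(m-\rho)\|_\delta+\|D^MH\|_{L^\infty(B_2)}\le e,\qquad \tau+\delta^{\min\{\alpha,1/2\}}\le e^4 .
$$
Then there is a constant $\rho'$ with $|\rho'-\rho|\le Ce$ such that, for $\delta\le\lambda\le\frac14$, the measure $m_\lambda(A)=\lambda^{-k}m(\lambda A)$ satisfies
$$
\|\chi(m_\lambda-\rho')\|_{\delta/\lambda}\le C\lambda e+C_\lambda e^2 .
$$
\end{proposition}

\begin{proof}
Let $\nu=\chi(m-\rho)$ and $F=H+K*\nu$. Fix $\phi_0\in C_c^\infty(B_{3/2})$ with $0\le\phi_0\le1$ and $\phi_0=1$ on $B_1$.

\emph{Step 1: the force is quadratically small.} Write $K=K^<+K^>$ with $K^<=\zeta(z/\delta)K$. Then $|K^<|\le C\delta|z|^{-\beta}$, while $K^>$ is smooth and odd, so that $K^>*m=K^>*\nu$ in $B_2$. Let $\phi\in C_c^M(B_2;\R^k)$. Multiply the expression in \eqref{eq:F} by $\phi$ and integrate against $m$, which equals $\rho\,dx+\nu$ in $B_2$. We get
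$$
\rho\int\phi\cdot(H+K^>*\nu)\,dx=-\int\phi\cdot H\,d\nu-\iint\phi(x)\cdot K^>(x-y)\,d\nu\,d\nu+O(e^4\|\phi\|_\infty).
$$
Since $\|K^<*\nu\|_{L^1}\le C\delta$, Lemma \ref{lem:norm} gives
\begin{equation}\label{eq:step1}
\Big|\int\phi\cdot F\,dx\Big|\le C\|\phi\|_{C^M}\,e\,(e+\|H\|_{C^M}).
\end{equation}
Let $P$ be the Taylor polynomial of $H$ of degree $M-1$, so that $\|H-P\|_{C^M}\le Ce$. Take $\phi=\phi_0P$ in \eqref{eq:step1}, and note that $|\int\phi\cdot(K*\nu)|\le Ce\|\phi\|_{C^M}$. All norms on these polynomials are equivalent, so $\|P\|^2\le C\|P\|(e+e\|P\|)$. For $e_0$ small we conclude that
\begin{equation}\label{eq:quad}
\|H\|_{C^M}\le Ce,\qquad \Big|\int\phi\cdot F\,dx\Big|\le Ce^2\|\phi\|_{C^M}.
\end{equation}

\emph{Step 2: stability controls high frequencies.} We use a decomposition of the type introduced in \cite{FL}. Let $\vartheta\ge0$ be a smooth radial function supported in $B_{1/2}$ and let $\Theta=\vartheta*\vartheta$. With a suitable normalization,
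$$
|z|^{-\beta}=\int_0^\delta r^{-\beta}\Theta(z/r)\frac{dr}r+\int_\delta^\infty r^{-\beta}\Theta(z/r)\frac{dr}r=:g^<(z)+g^>(z).
$$
We have $g^<\ge0$ and $\int g^<=C\delta^\alpha$. Also $\hat\Theta\ge0$, and $\hat\Theta\ge c$ on $B_2$. Hence $\widehat{g^>}\ge0$, and $\widehat{g^>}\ge c\langle\xi\rangle^{-\alpha}$ for $|\xi|\le1/\delta$. Set
$$
J=-\dive K-\alpha g^<=\alpha g^>+S .
$$
This kernel is supported in $B_1$ and satisfies $|D^jJ|\le C(\delta+|z|)^{-\beta-j}$ and $\int J=O(\delta^\alpha)$.

In \eqref{eq:S} we may drop $g^<$, because of its sign. Restoring the term $y=x$ costs at most $|J(0)|\delta^k\le C\delta^\alpha$. So $\dive H-J*\nu\ge-Ce^4$ on $\supp m\cap B_2$. Integrating against $\phi_0^2\,m$, we find
$$
\iint\phi_0^2(x)J(x-y)\,d\nu\,d\nu\le\int\phi_0^2\dive H\,d\nu+\rho\int\phi_0^2\,(\dive H-J*\nu)\,dx+Ce^4 .
$$
The first term on the right is at most $Ce^2$. So is the second one, by \eqref{eq:quad}, since $\dive H-J*\nu=\dive F+\alpha g^<*\nu$. On the left, Lemma \ref{lem:norm}(ii) allows us to replace $\phi_0^2(x)$ by $\phi_0(x)\phi_0(y)$ with an error $Ce^2$. The smooth part $S$ of $J$ also contributes at most $Ce^2$. Therefore
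$$
\int_{|\xi|\le1/\delta}|\widehat{\phi_0\nu}|^2\langle\xi\rangle^{-\alpha}d\xi\le Ce^2 .
$$
Together with Lemma \ref{lem:norm}(iii) for the frequencies above $1/\delta$, this shows that, for every $A\ge1$,
\begin{equation}\label{eq:high}
\mbox{the frequencies $|\xi|\ge A$ contribute at most $CA^{-1/2}e^2+Ce^4$ to }\|\phi_0\nu\|_\delta^2 .
\end{equation}

\emph{Step 3: inversion.} The kernel $|z|^{-\beta}$ is a multiple of the fundamental solution of $(-\Delta)^{\alpha/2}$. Multiply the convolution kernel of this operator by $\zeta(4z)$ and by a suitable constant. By \eqref{eq:divK}, we obtain a distribution $\mathcal E$ of order at most $k+1$, supported in $B_{1/4}$, such that $\mathcal E*\dive K=\delta_0-S_1$ with $S_1\in C_c^\infty$. In $B_{7/4}$ we can then write
$$
\nu=h+\nu',\qquad h=S_1*\nu-\mathcal E*\dive H,\qquad \nu'=\mathcal E*\dive F .
$$
By \eqref{eq:quad}, $\|h\|_{C^1}\le Ce$ and $|\widehat{\phi_0\nu'}(\xi)|\le Ce^2\langle\xi\rangle^{M+k+2}$. Use the last bound for $|\xi|\le A$. For $|\xi|\ge A$, use $\phi_0\nu'=\phi_0\nu-\phi_0h$ and \eqref{eq:high}. This gives
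$$
\|\phi_0\nu'\|_\delta\le CA^{-1/4}e+C_Ae^2 .
$$
Let $\rho'=\rho+h(0)$. In $B_4$, the measure $m_\lambda-\rho'$ is the sum of $h(\lambda x)-h(0)$ and of the rescaling of $\phi_0\nu'$. Hence
$$
\|\chi(m_\lambda-\rho')\|_{\delta/\lambda}\le C\lambda e+C_\lambda\|\phi_0\nu'\|_\delta ,
$$
and it remains to choose $A$ large, depending on $\lambda$.
\end{proof}

\section{The $\eps$-regularity estimate}

Let $\omega_k$ be the volume of the unit ball of $\R^k$, and set
$$
\theta=\tfrac13\min\{\alpha,1\},\quad q=\tfrac\theta{10},\quad \gamma_0=\min\{\tfrac\theta2,\kappa\},\quad \gamma=\tfrac{\gamma_0}5,\quad \Lambda=2^{k+3}\omega_k .
$$
We separate the long range part of the interaction by writing
$$
W^R(z)=W(z)-\zeta(z/R)\big(W(z)-W(Re_1)\big),\qquad \psi^R=W^R*\mu .
$$
The function $W^R$ is smooth and is constant in $B_{R/2}$. On bounded sets it satisfies $|D^jW^R(z)|\le C(R+|z|)^{2-\beta-j}$ for $j\ge1$.

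In this section, $C$ and $c$ depend only on $N$ and $\beta$. The constants $C_*$, $c_*$, $R_*$ and $L$ may also depend on $A_0$ and $C_0$ below, on the constants in (H2), and on bounds for the derivatives of $W$ in a fixed annulus.

\begin{proposition}\label{prop:eps}
There are small constants $\eta,\eta_0>0$, depending only on $N$ and $\beta$, with the following property. Let $C_0>0$, and let $A_0\ge0$ be a symmetric matrix whose kernel $T_0$ has dimension $k$. Then there are $R_*$ and $L$ such that the following holds. Let $\mu$ be stable, with support of diameter at most $C_0$, and let $x_0\in\supp\mu$. Let $R_0\le R_*$, $\rho_0\ge R_0^q$ and $0<\ell\le R_0/L$. Assume that the atoms of $\mu$ have mass at most $\rho_0\ell^k$, and that:
\begin{enumerate}
\item[(a)] $\mu(B_r(x_0))\le\min\{C_0r^{k-q},\,\Lambda\rho_0r^{k+1}/R_0\}$ for all $r\ge R_0$;
\item[(b)] $|D^2\psi^{R_0}(x_0)-A_0|\le C_0R_0^\theta$;
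\item[(c)] $|\int\phi\,d\mu_{x_0,R_0}-\int_{T_0}\phi\,d\H^k|\le\eta_0$ for every $1$-Lipschitz function $\phi$ supported in $B_8$.
\end{enumerate}
Let $x_1\in\supp\mu\cap B_{\eta_0R_0}(x_0)$ and $R=2^{-j}R_0\ge L\ell$, $j\ge0$. Then there are $\rho\in[\frac12,2]$ and a $k$-plane $T$ with $|T-T_0|\le C_*R_0^\theta$ such that:
\begin{enumerate}
\item[(i)] $\int_{0<|X-Y|<1}|X-Y|^{-\beta}d\mu_{x_1,R}(Y)\le C$ for $X\in\supp\mu_{x_1,R}\cap\overline{B_6}$;
\item[(ii)] $\supp\mu_{x_1,R}\cap\overline{B_6}$ is a graph over a subset of $T$, with Lipschitz constant $C_*R^\theta$;
\item[(iii)] the projection $m_R$ of $\mu_{x_1,R}|_{\overline{B_6}}$ onto $T$ satisfies
$$
\|\chi(m_R-\rho)\|_{\ell/R}\le\omega(R):=\eta\,(R/R_0)^{1/2}+R^\gamma+(\ell/R)^\gamma .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
We call the numbers $2^{-j}R_0$, $j\in\mathbb Z$, dyadic. Fix $x_1$ and a dyadic $R_1\in[L\ell,R_0]$, and assume that
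\begin{equation}\label{eq:ind}
\mu(B_r(x_1))\le C_2\,\rho_0r^k\quad\mbox{for all dyadic } r\in[R_1,R_0],
\end{equation}
where $C_2=\max\{2^{k+1}\Lambda,\,3\cdot2^k\int\chi\}$. For $R_1=R_0$ this follows from (a). We will prove (i)--(iii) for all dyadic $R\in[R_1,R_0]$, with one plane $T$. Conclusion (iii) at $R=R_1$ gives \eqref{eq:ind} for $r=R_1/2$, so the proposition follows by induction on $R_1$.

\emph{Step 1: the long range potential.} By (a) and (c), $\rho_0\le C_*R_0^{-q}$. Hence, for $r\ge R_1$,
\begin{equation}\label{eq:growth}
\mu(B_r(x_1))\le C\rho_0r^k\max\{1,r/R_0\},\qquad \mu(B_r(x_1))\le C_*r^{k-q}.
\end{equation}
Let $R\in[R_1,R_0]$ be dyadic. Summing over dyadic annuli gives
\begin{gather*}
R^j|D^{j+2}\psi^R|\le C_*R^{\min\{j,\alpha\}-2q}\quad\mbox{in }B_{20R}(x_1),\quad 1\le j\le M,\\
|D^2\psi^R(x_1)-\mathcal A|\le C_*R^{\alpha-q},\qquad\mbox{where }\mathcal A:=D^2\psi^{R_1}(x_1).
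\end{gather*}
In particular $|\mathcal A-A_0|\le C_*R_0^\theta$. Let $T$ be spanned by the eigenvectors of the $k$ smallest eigenvalues of $\mathcal A$. Then $|T-T_0|\le C_*R_0^\theta$, the matrix $\mathcal A$ is block diagonal in the coordinates $X=(x,x')\in T\times T^\perp$, and $\mathcal A\ge c_*$ on $T^\perp$. We denote derivatives along $T$ and $T^\perp$ by $\na_T$ and $\na'$. If $k=N$, the normal variables are absent from what follows.

Let $\tilde\mu=\mu_{x_1,R}$ and
\begin{gather*}
\Phi(X)=R^{-2}\psi^R(x_1+RX),\qquad \sigma=\rho_0R^\alpha,\\
W_R(Z)=R^{\beta-2}\zeta(Z)\big(W(RZ)-W(Re_1)\big).
\end{gather*}
We have $R^{\alpha+q}\le\sigma\le C_*R^{\alpha-q}$, and $|D^j(W_R-V_0)(Z)|\le C_*R^\kappa|Z|^{2-\beta-j}$ for $1\le j\le M+2$. On $\supp\tilde\mu$, conditions \eqref{eq:stable} become
\begin{equation}\label{eq:resc}
\na\Phi(X)+\sigma\!\int_{Y\neq X}\!\na W_R(X-Y)\,d\tilde\mu=0,\qquad
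D^2\Phi(X)+\sigma\!\int_{Y\ne X}\!D^2W_R(X-Y)\,d\tilde\mu\ge0 .
\end{equation}
Put $w_j=R^{\min\{(j+1)\theta,\,\alpha-2q\}}$. The bounds above give
\begin{equation}\label{eq:w}
|D^j(D^2\Phi-\mathcal A)|\le C_*w_j\quad\mbox{in }B_{20},\quad 0\le j\le M .
\end{equation}
Note that $w_0=R^\theta$, $w_{M-1}=w_M=R^{\alpha-2q}$ and $w_iw_j\le R^\theta w_{i+j}$.

\emph{Step 2: elimination of the normal variables.} For $|x|\le6$, define $f(x)\in T^\perp$ by $\na'\Phi(x,f(x))=\na'\Phi(0)$ and $f(0)=0$. Then $Df=-(\na'^2\Phi)^{-1}\na_T\na'\Phi$, evaluated at $(x,f(x))$. By \eqref{eq:w}, the chain rule and induction, $|D^{j+1}f|\le C_*w_j$ for $0\le j\le M-1$. Set
$$
H(x)=\sigma^{-1}\na_T\Phi(x,f(x)).
$$
We have $\sigma DH=\na_T^2\Phi+\na'\na_T\Phi\,Df$. Differentiate this $M-1$ more times. Every term that contains a derivative of $f$ is bounded by $C_*R^\theta w_{M-1}$, and so is the error made by evaluating at $(x,0)$. Since $\theta-3q\ge\gamma_0$,
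\begin{equation}\label{eq:DMH}
D^MH(x)=\sigma^{-1}\na_T^{M+1}\Phi(x,0)+O(C_*R^{\gamma_0}).
\end{equation}

Let $I(X)$ be the integral in (i), and let $I^*$ be $1$ plus its supremum over $\supp\tilde\mu\cap\overline{B_6}$. This is finite because $\mu$ is stable. Let $X$ belong to this set, which also contains $0$. By \eqref{eq:resc}, $|\na'\Phi(X)-\na'\Phi(0)|\le C\sigma I^*$, and so $|x'-f(x)|\le C_*\sigma I^*$. By \eqref{eq:w}, replacing $X$ by $(x,f(x))$ changes $\sigma^{-1}\na_T\Phi$ and $\sigma^{-1}D^2\Phi$ by at most $C_*R^\theta I^*$.

Now test the matrix inequality in \eqref{eq:resc} with the vectors $v_i=(e_i,\partial_if(x))$, $1\le i\le k$. At the point $(x,f(x))$, the vector $D^2\Phi\,v_i$ has no normal component, so $D^2\Phi\,v_i\cdot v_i=\sigma\,\partial_iH_i$. We obtain
\begin{align}
\Big|H(x)+\int_{Y\ne X}\na_TV_0(X-Y)\,d\tilde\mu(Y)\Big|&\le C_*R^{\gamma_0}I^*,\label{eq:F2}\\
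\dive H(x)+\int_{Y\ne X}\Delta_TV_0(X-Y)\,d\tilde\mu(Y)&\ge-C_*R^{\gamma_0}I^* .\label{eq:S2}
\end{align}

\emph{Step 3: the influence of larger scales.} For dyadic $r\ge R$, write $W^r-W^{2r}=r^{2-\beta}U_r(\cdot/r)$. The function $U_r$ is smooth and supported in $B_2$. Up to an error $C_*r^\kappa$ in $C^{M+2}$, it equals a fixed smooth function $U$. Its contribution to the first term in \eqref{eq:DMH} is
\begin{equation}\label{eq:piece}
\Big(\frac Rr\Big)^{M-1-\alpha}\int\na_T^{M+1}U_r\Big(\frac Rr(x,0)-Y\Big)\,d\mu_{x_1,r}(Y),
\end{equation}
and $M-1-\alpha\ge3$. The scales with $C_*r^\kappa\ge1$ contribute at most $C_*R^{M-1}/\sigma\le C_*R^2$ in total. At the other scales, the integral in \eqref{eq:piece} is at most $C\max\{1,r/R_0\}$, by \eqref{eq:growth}. Summing, we get
\begin{equation}\label{eq:crude}
\|D^MH\|_{L^\infty(B_6)}\le C .
\end{equation}

Suppose next that $R\le\eta R_0$, and that (ii) and (iii) hold at all dyadic scales between $R$ and $R_0$. If $4r\le R_0$, we may replace $U_r$ by $U$, and $Y$ by its projection onto $T$, with an error $C_*r^{\gamma_0}$. The resulting test function is a derivative along $T$, so it has integral zero over $T$. By (iii) at scale $4r$, the integral in \eqref{eq:piece} is then at most $C\omega(4r)\le C(r/R)^{1/2}\omega(R)$. The scales with $4r>R_0$ contribute at most $C(R/R_0)^3+C_*R^2\le C\omega(R)$. Hence
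\begin{equation}\label{eq:fine}
\|D^MH\|_{L^\infty(B_6)}\le C\omega(R).
\end{equation}

\emph{Step 4: a priori bounds.} We claim that, if $\|\chi(m_R-\rho)\|_{H^{-M}}\le c$ for some $\rho\in[\frac12,2]$ and a small constant $c$, then (i) and (ii) hold.

On $B_1$ we have $\Delta_TV_0(Z)\le-\alpha|Z|^{-\beta}+C$. So \eqref{eq:S2} gives
$$
I^*\le C\big(1+\|H\|_{C^1(B_6)}\big)\le C(1+\|P\|),
$$
where $P$ is the Taylor polynomial of $H$ of degree $M-1$ and we used \eqref{eq:crude}. Multiply the expression in \eqref{eq:F2} by $\chi P$ and integrate against $\tilde\mu|_{\overline{B_6}}$. We have $\int\chi|P|^2dm_R\ge c\|P\|^2$, and $|\na V_0(Z)|\le t|Z|^{-\beta}+C_t$ for every $t>0$. Therefore
$$
\|P\|\le C_t+C(t+C_*R^{\gamma_0})I^* .
$$
Taking $t$ and $R_*$ small, we get $I^*\le C$, which is (i).

Let $X,Y\in\supp\tilde\mu\cap\overline{B_6}$. Inequality \eqref{eq:lip} for $W_R$ shows that the short range forces at $X$ and at $Y$ differ by at most $CI^*|X-Y|$. By \eqref{eq:resc} and \eqref{eq:w},
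$$
c_*|x'-y'|-C_*R^\theta|X-Y|\le|\na'\Phi(X)-\na'\Phi(Y)|\le C\sigma|X-Y| ,
$$
which proves (ii).

It follows that $m_R\in\mathcal M_{\ell/R}$, with $C_1$ depending only on $N$ and $\beta$. Moreover, by (ii) we may replace $X-Y$ by $x-y$ in \eqref{eq:F2} and \eqref{eq:S2} when $|x|<2$. Thus \eqref{eq:F} and \eqref{eq:S} hold for $m_R$, with $\tau=C_*R^{\gamma_0}$.

\emph{Step 5: iteration.} Let $\lambda$ and $\eta$ be negative powers of $2$. Suppose that $R\le\eta R_0$, that $\lambda R\ge R_1$, and that (i)--(iii) hold at the scales between $R$ and $R_0$. By \eqref{eq:fine}, Step 4 and the choice of $\gamma$, Proposition \ref{prop:decay} applies with $e=C\omega(R)$. By (ii), the rescaling of $m_R$ agrees with $m_{\lambda R}$ in $B_4$. We obtain $\rho'$ with $|\rho'-\rho|\le C\omega(R)$ and
$$
\|\chi(m_{\lambda R}-\rho')\|_{\ell/(\lambda R)}\le C\lambda\,\omega(R)+C_\lambda\,\omega(R)^2 .
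$$
Choose $\lambda$ with $C\lambda\le\frac12\lambda^{1/2}$. If $R_*$ is small and $L$ is large, the sum of $\omega(r)$ over all dyadic $r\in[L\ell,R_0]$ is at most $C\eta$. For $\eta$ small, the right hand side above is then at most $\lambda^{1/2}\omega(R)\le\omega(\lambda R)$, and the total change of $\rho$ along the iteration is less than $\frac12$. This gives (iii) at scale $\lambda R$, and Step 4 gives (i) and (ii).

It remains to start the iteration on the finitely many scales $R\ge\lambda\eta R_0$, where we take $\rho=1$. By (c), $\|\chi(m_R-1)\|_{H^{-M}}$ is as small as we wish at these scales, if $\eta_0$ and then $R_*$ are small. So Step 4 applies. Lemma \ref{lem:norm}(iii) then shows that $\|\chi(m_R-1)\|_{\ell/R}\le\eta(\lambda\eta)^{1/2}\le\omega(R)$, after decreasing $\eta_0$ and $R_*$ and increasing $L$.
\end{proof}

\section{Smoothness of $\mu$ and of its support}

Throughout this section the hypotheses of Proposition \ref{prop:eps} hold, $\pi$ is the projection onto $T_0$, and $r_0=\eta_0R_0/4$. By (ii), $\supp\mu\cap\overline{B_{6R_0}}(x_0)$ is a graph over a subset of $T_0$ with small Lipschitz constant.

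\begin{lemma}[No holes]\label{lem:holes}
Every $z\in T_0$ with $|z-\pi x_0|\le r_0$ is within distance $2L\ell$ of the projection of this graph.
\end{lemma}

\begin{proof}
Let $x_1$ be a point of the graph that minimizes $r=|\pi x_1-z|$. Then $r\le r_0$, and hence $x_1\in B_{\eta_0R_0}(x_0)$. If $r>2L\ell$, apply Proposition \ref{prop:eps} with a dyadic $R\in(r/2,r]$. Since $T$ is close to $T_0$, the measure $m_R$ vanishes on a ball of radius $\frac12$ contained in $B_3$. This contradicts (iii).
\end{proof}

\begin{proposition}\label{prop:smooth}
If $\mu$ is also an $\eps$-minimizer, then $\supp\mu\cap B_{r_0}(x_0)\subset\mathcal R_k$.
\end{proposition}

\begin{proof}
\emph{Step 1: H\"older regularity.} There are no atoms, so $\ell$ can be taken arbitrarily small. By (iii), $\mu(B_r(x))\le C'r^k$ for $x\in B_{2r_0}(x_0)$ and all $r>0$. Hence $|D^2\psi-D^2\psi^R|\le C'R^\alpha$ and $|D^3\psi^R|\le C'R^{\theta-1}$ in this ball, and $D^2\psi$ is $C^\theta$ there. Moreover $|D^2\psi-A_0|\le C_*R_0^\theta$.

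Let $\na'$ now denote derivatives along $T_0^\perp$. By the implicit function theorem, the set $\{\na'\psi=0\}$ is a $C^{1,\theta}$ graph $X(y)=(y,f(y))$ over the disc $\{|y-\pi x_0|<r_0\}$. It contains the support, and by Lemma \ref{lem:holes} it coincides with the support. The Hessian vanishes along this graph and is positive on $T_0^\perp$, so the graph lies in $S_k$.

Let $\phi\in C_c^\infty(B_1)$ be radial with $\int_{\R^k}\phi=1$, and set $u_R(x)=R^{-k}\int\phi((y-x)/R)\,d\mu(y)$. By (ii) and (iii),
$$
|u_{R'}(x_2)-u_R(x_1)|\le C'R^\gamma
$$
whenever $x_1,x_2$ lie on the graph, $|x_1-x_2|\le R$ and $R'\in\{R,R/2\}$. So $u_R$ converges along dyadic scales to a $C^\gamma$ function, which is at least $\rho_0/2$. This function is the density of $\mu$ with respect to $\H^k$. Locally, $\mu$ is therefore the image under $X$ of $\varrho(y)\,dy$, with $\varrho\in C^\gamma$ positive.

\emph{Step 2: bootstrap.} Assume that locally $\varrho\in C^t$ and $f\in C^u$, where $t>0$ and $u>1$ are not integers. We show that
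\begin{align}
f&\in C^{u'}\quad\mbox{for all }u'<\min\{t+1+\alpha,\ u+\gamma\},\label{eq:bootf}\\
\varrho&\in C^{t'}\quad\mbox{for all }t'<\min\{t,\ u-1-\alpha\}+\gamma .\label{eq:bootrho}
\end{align}
Repeated use of \eqref{eq:bootf} brings $u$ arbitrarily close to $t+1+\alpha$, and then \eqref{eq:bootrho} increases $t$ by $\gamma/2$. So these two statements imply the proposition.

Take any base point and translate it to $y=0$. All estimates below are locally uniform in the base point. We write $g\equiv O(a)$ if, for every $a'<a$, $g(x)$ is a polynomial plus $O(|x|^{a'})$. Suppose that a kernel $G$, supported in a bounded set of $y$, satisfies
$$
\int_{|y|\le2|x|}|G(x,y)|\,dy\le C|x|^a,\qquad |D_x^jG(x,y)|\le C_j|y|^{a-k-j}\quad\mbox{for }|x|\le|y|/2 .
$$
Subtracting its Taylor polynomial in $x$, we see that
\begin{equation}\label{eq:taylor}
\int G(x,y)\,dy\equiv O(a).
\end{equation}

Let $X_0=(y,f_0)$ and $\varrho_0$ be the Taylor polynomials of $X$ and $\varrho$ at $0$. Let $\chi_0$ be a fixed cutoff equal to $1$ near the base point, and let $s=\chi_0(\varrho-\varrho_0)$. Near $x=0$, up to a smooth function, $\na\psi(X_0(x))$ equals $G_1+G_2+G_3$, where
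\begin{align*}
G_1&=\int\na W(X_0(x)-X_0(y))\,\chi_0\varrho_0\,dy,\\
G_2&=\int\na W(X_0(x)-X_0(y))\,s\,dy,\\
G_3&=\int\big[\na W(X_0(x)-X(y))-\na W(X_0(x)-X_0(y))\big]\chi_0\varrho\,dy .
\end{align*}
The function $G_1$ is smooth, as one sees by setting $y=x+z$ and differentiating under the integral. By \eqref{eq:taylor}, $G_2\equiv O(t+1+\alpha)$ and $G_3\equiv O(u+\alpha)$. On the other hand, $\na\psi(X(x))=0$, and so
\begin{equation}\label{eq:expand}
\na\psi(X_0(x))=D^2\psi(X(0))\,(X_0(x)-X(x))+O(|x|^{u+\theta}).
\end{equation}
The normal block of the Hessian is invertible. The normal component of \eqref{eq:expand} thus gives $f\equiv O(\min\{t+1+\alpha,u+\gamma\})$. This proves \eqref{eq:bootf}, by Campanato's characterization of H\"older spaces.

Next let $B=DX(0)$. Since $B^{\mathsf T}D^2\psi(X(0))=0$, multiplying \eqref{eq:expand} by $B^{\mathsf T}$ gives $B^{\mathsf T}G_2\equiv O(u+\gamma)$. Replace the kernel of $B^{\mathsf T}G_2$ by $K_B(x-y)$, where $K_B(z)=B^{\mathsf T}\na V(Bz)$. By (H2), the difference of the two kernels gains a factor $(|x|+|y|)^\gamma$ in each of the above bounds. By \eqref{eq:taylor},
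$$
K_B*s\equiv O(a),\qquad a=\min\{t+1+\alpha,\ u\}+\gamma .
$$
Away from the origin, $\widehat{K_B}$ is smooth, nonvanishing and homogeneous of degree $-1-\alpha$. So each Schwartz function $\phi$ with spectrum in an annulus can be written as $\Xi*K_B$, where $\Xi$ is a Schwartz vector field with spectrum in the same annulus. All moments of $\Xi$ vanish. With $\phi_r=r^{-k}\phi(\cdot/r)$, we get
$$
\phi_r*s(0)=r^{-1-\alpha}\,\Xi_r*(K_B*s)(0)=O(r^{a'-1-\alpha})\quad\mbox{for all }a'<a .
$$
Since $\chi_0\varrho_0$ is smooth, the same bound holds for $\phi_r*(\chi_0\varrho)(0)$. The Littlewood-Paley characterization of H\"older spaces now gives \eqref{eq:bootrho}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Take $A_0=D^2\psi(x_0)$. We have $\mu(B_r(x_0))\le2\omega_k\rho_0r^k$ for small $r$. This gives (a) for all small $R_0$ and a fixed $C_0$. It also gives (b), because
$$
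|D^2\psi^{R_0}(x_0)-A_0|\le C'\int_{B_{R_0}(x_0)}|x_0-y|^{-\beta}d\mu(y)\le C'R_0^\alpha .
$$
Condition (c) holds for small $R_0$ by assumption, and Proposition \ref{prop:smooth} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
Let $\rho_0$ be the density of $\mu$ at $x_0$. As in the last proof, (a)--(c) hold for $\mu$ at a small fixed scale $R_0$. We may assume that they hold with room to spare, by the choice of $\Lambda$ and by enlarging $C_0$. Choose $x_j\in\supp\mu_j$ with $x_j\to x_0$. By weak convergence, (a)--(c) hold for $\mu_j$ at $x_j$ when $j$ is large. The constants $R_*$ and $L$ do not depend on $j$.

Part (i) now follows from Proposition \ref{prop:smooth}. In part (ii), $n\to\infty$ because $\mu$ has no atoms, and we take $\ell=(n\rho_0)^{-1/k}$. Conclusion (i) of Proposition \ref{prop:eps}, at the smallest dyadic $R\ge L\ell$, shows that two particles at distance $d<R$ satisfy $(\ell/R)^k(d/R)^{-\beta}\le C$. Hence $d\ge c_*\ell$. The other assertions follow from conclusions (ii) and (iii) and from Lemma \ref{lem:holes}.
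\end{proof}

\section{The dimension gap: Proof of Theorem \ref{thm:main}}

The set of points where \eqref{eq:drop} holds has Hausdorff dimension at most $k-\eps_0$, by the Vitali covering lemma. In view of Lemma \ref{lem:graphs}, it is thus enough to prove the last assertion of the theorem for each $k>\beta$. We will choose, in this order, integers $l_1<l$ and small numbers $t$ and $\eps_0\le q$, all depending only on $N$ and $\beta$.

Suppose that the assertion fails. By Lemma \ref{lem:graphs}, there is a compact set $G\subset S_k\setminus\mathcal R_k$ with $\mu(G)>0$ and with the following properties. It is a $t$-Lipschitz graph over a subset of a plane $T_G$, and $|T(x)-T_G|\le t$ on $G$. For some $C_0$,
\begin{equation}\label{eq:frost}
\mu(B_r(x))\le C_0r^{k-\eps_0}\quad\mbox{for all } x\in G\mbox{ and } r>0 .
\end{equation}
Let $\nu$ be the projection of $\mu|_G/\mu(G)$ onto $T_G\cong\R^k$. We identify points of $G$ with their projections, and denote by $Q_n(x)$ the dyadic cube of side $2^{-n}$ that contains $x$.

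\emph{Step 1: most scales are uniform.} By \eqref{eq:frost}, the entropies
$$
h_n=\int\log_2\big(2^{nk}\nu(Q_n(x))\big)\,d\nu(x)
$$
satisfy $h_n\le\eps_0n+O(1)$. Let $D_n(x)\ge0$ be the relative entropy, with respect to the uniform law, of the distribution of $\nu$ among the $2^{lk}$ subcubes of $Q_n(x)$. Then $\int D_n\,d\nu=h_{n+l}-h_n$, and so
$$
\limsup_{J\to\infty}\frac1J\sum_{n=1}^J\int D_n\,d\nu\le l\eps_0 .
$$
Say that $n$ is \emph{uniform} for $x$ if $D_n(x)\le\sqrt{\eps_0}$ and $\mathrm{dist}(x,\partial Q_n(x))\ge9\cdot2^{-n-l_1}$. By the inequalities of Markov and Pinsker, the average over $n\le J$ of the probability that $n$ is not uniform is asymptotically at most
$$
l\sqrt{\eps_0}+C2^{-l_1}+C\eps_0^{1/4}.
$$
We require this to be at most $\frac1{2(k+1)}$.

\emph{Step 2: many scales have controlled growth.} For $n\in\mathbb Z$, let
$$
a_n(x)=\log_2\big(2^{n(k+1)}\mu(B_{2^{-n}}(x))\big),
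$$
and call $n$ a \emph{record} for $x$ if $a_n(x)\ge a_j(x)$ for all $j\le n$. Any finite measure on $\R^k$ has positive lower $k$-density at almost every point of itself. So, for $\nu$-a.e. $x$, we have $a_n(x)\ge n-C_x$ for $n\ge0$. Also $a_{n+1}\le a_n+k+1$, and $a_n\to-\infty$ as $n\to-\infty$. Hence the records have lower density at least $\frac1{k+1}$ in the positive integers.

\emph{Step 3: conclusion.} By the first two steps and Fatou's lemma, there is a set of points $x$ of positive $\nu$ measure for which infinitely many $n$ are uniform and have $n+l_1$ as a record. Choose such a point $x_0$ which is also a density point of $G$ for $\mu$, and which satisfies the lower bound of Step 2. For such an $n$, set
$$
R_0=2^{-n-l_1},\qquad \rho_0=2^{nk}\mu(G)\,\nu(Q_n(x_0)),\qquad A_0=D^2\psi(x_0).
$$
We check the hypotheses of Proposition \ref{prop:eps} for large $n$. The projection of $B_{8R_0}(x_0)$ lies in $Q_n(x_0)$. By Pinsker's inequality, the left hand side of (c) is at most
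$$
C\big(2^{l_1k}\eps_0^{1/4}+2^{l_1-l}+t\big)+o(1),
$$
where $o(1)$ accounts for the mass outside $G$. This is less than $\eta_0$ for a suitable choice of $l$, $t$ and $\eps_0$.

It follows that $\mu(B_{R_0}(x_0))$ is within a factor $2$ of $\omega_k\rho_0R_0^k$. By Step 2, $\rho_0$ is bounded below independently of $n$, and so $\rho_0\ge R_0^q$. The record property gives, for $r\ge R_0$,
$$
\mu(B_r(x_0))\le(2r/R_0)^{k+1}\mu(B_{R_0}(x_0))\le\Lambda\rho_0r^{k+1}/R_0 .
$$
The other bound in (a), and also (b), follow from \eqref{eq:frost} after enlarging $C_0$ independently of $n$. By Proposition \ref{prop:smooth}, $x_0$ is regular. This contradicts $x_0\in G$ and completes the proof. \qed

\appendix
\section{Proof of Lemma \ref{lem:norm}}

(i) The first two inequalities compare the weight in \eqref{eq:norm} with $\langle\xi\rangle^{2-2M}$ and with $1$. The third follows from Peetre's inequality $\langle\xi+\xi'\rangle\le2\langle\xi\rangle\langle\xi'\rangle$, applied to both factors of the weight. The constant is uniform for $\delta\le1$.

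(ii) A dyadic partition of unity in $x-y$ gives $G=\sum G_r$, where $r=2^i\delta\le2$. Here $G_r$ is supported in $\{|x-y|\le2r\}$, and its derivatives are bounded by $Cr^{1-\beta-|a|-|b|}$. Write $\nu=(1-r^2\Delta)^{M/2}g$ and integrate by parts in both variables. Schur's test gives
$$
\Big|\iint G_r\,d\nu\,d\nu\Big|\le Cr^{1+\alpha}\|g\|_{L^2}^2=Cr^{1+\alpha}\int|\hat\nu|^2\langle r\xi\rangle^{-2M}d\xi\le Cr^{1/2}\|\nu\|_\delta^2 .
$$
In the last step we used $r\langle\xi\rangle\le C\langle r\xi\rangle$ and $\langle\delta\xi\rangle\le\langle r\xi\rangle$. It remains to sum over $r$.

(iii) The smooth part $\phi\rho$ clearly satisfies the bound. The Bessel kernel with Fourier transform $\langle\xi\rangle^{-2k}$ is bounded by $C\min\{1,|z|^{-\beta}\}$. Separating the diagonal, we get for $\delta\le r\le1$
$$
\int|\widehat{\phi m}|^2\langle r\xi\rangle^{-2k}d\xi\le Cr^{-k}(r^\beta+\delta^k)\le Cr^{-\alpha}.
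$$
So the frequencies $|\xi|\approx1/r$ contribute at most $Cr^{1/2}$ to $\|\phi m\|_\delta^2$. Taking $r=\delta$, all the frequencies above $1/\delta$ contribute at most $C\delta^{1/2}$. Summing over dyadic $r$ gives the claim. \qed

\end{document}
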